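\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{prop}[definition]{Proposition}
\newtheorem{thm}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\Eb}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\Zb}{\mathbb Z}
\newcommand{\Tc}{\mathcal T}
\newcommand{\Nc}{\mathcal N}
\newcommand{\af}{\mathfrak a}
\newcommand{\bfr}{\mathfrak b}
\newcommand{\vp}{\boldsymbol p}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Cov}{Cov}

\title{The Cardy--Ostlund law for dimers with weak random weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The height function of the planar dimer model with independent random edge weights is predicted to be super-rough: its variance at distance $r$ should contain a term proportional to $\log^2r$. We prove this in the weak disorder limit. For weights $e^{\sigma\omega}$ on the honeycomb torus and distances up to $\exp(\lambda_0\sigma^{-2})$, with $\lambda_0>0$ a small constant, the thermal average of a height difference is asymptotically Gaussian with variance
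\[\tfrac{\sqrt3}{\pi^3}\,\sigma^2\log r+\tfrac{3}{2\pi^4}\,\sigma^4\log^2r.\]
The result extends to finitely dependent weights, for some of which only the second term is present.

The disorder is marginal, so that about $\sigma^{-2}$ scales contribute comparably. We control all of them by a nonlinear flow for the Kasteleyn matrix, with sub-Gaussian bounds that are uniform in the scale. We derive the one-loop equations for its two marginal couplings, and recover the height by differentiating the flow with respect to a point flux.
\end{abstract}

\maketitle

\section{Introduction}
This paper derives the squared logarithm in the height fluctuations of a dimer model with bulk disorder. We work in the regime where the strength of the disorder tends to zero and distances are exponentially large in its inverse square. No integrability of the weights is assumed.

\subsection{The main result}
Let $v_0=0$, $v_1=(1,0)$, $v_2=(0,1)$. The honeycomb lattice consists of a white and a black copy of $\Zb^2$, with an edge $(x,j)$ joining the white vertex $x$ to the black vertex $x+v_j$. We draw it with the edges of type $0$ contracted. The faces are then unit squares, which we label by their lower left corners. Rotation by $2\pi/3$ acts by $(x,j)\mapsto(\rho x,j+1\bmod 3)$, where $\rho$ is linear, $\rho v_1=v_2-v_1$ and $\rho v_2=-v_1$.

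Let $(\xi_x)_{x\in\Zb^2}$ be i.i.d.\ and let $\omega_{x,j}=F_j((\xi_{x+z})_{|z|\le R_0})$ for fixed $F_j$ and $R_0$. We assume that the $\omega_{x,j}$ are centered and sub-Gaussian, and that their joint law is invariant under the rotation. With $\zeta=e^{2\pi i/3}$ and $p_*=(2\pi/3,4\pi/3)$, define the nonnegative constants
\begin{equation}\label{eq.ab}
\af=\sum_{x,j,k}\zeta^{j-k}\,\Eb(\omega_{0,j}\omega_{x,k}),\qquad \bfr=\sum_{x,j,k}\zeta^{j-k}e^{ip_*\cdot x}\,\Eb(\omega_{0,j}\omega_{x,k}),
\end{equation}
and the function
\begin{equation}\label{eq.Psi}
\Psi(s)=\frac{\af}{\sqrt3\,\pi^3}\,s+\frac{\bfr^2}{6\pi^4}\,s^2 .
\end{equation}

On the torus of side $L$, take $\xi$ to be i.i.d.\ on $(\Zb/L\Zb)^2$, and give a perfect matching $\mathcal M$ probability proportional to $\prod_{e\in\mathcal M}e^{\sigma\omega_e}$. Write $\langle\cdot\rangle$ for the expectation over $\mathcal M$ and $\Eb$ for the expectation over $\xi$. The height function of $\mathcal M$, lifted to the plane, is defined by
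\[h(z)-h(z-v_2)=\mathbf 1_{(z,1)\in\mathcal M}-\tfrac13,\qquad h(z)-h(z-v_1)=\tfrac13-\mathbf 1_{(z,2)\in\mathcal M}.\]
We study the random field $\bar h(z)=\langle h(z)-h(0)\rangle$.

\begin{thm}\label{thm.main}
There are $\lambda_0,\delta_0>0$ such that the following holds as $\sigma\to0$, uniformly in $L\le\exp(\lambda_0\sigma^{-2})$ not divisible by $3$. If $1\le|a-b|\le\sigma^3L$, then
\begin{equation}\label{eq.main}
\Eb\big(\bar h(a)-\bar h(b)\big)^2=\Psi\big(\sigma^2\log|a-b|\big)+O(\sigma^{\delta_0}).
\end{equation}
Moreover $\bar h$ is asymptotically Gaussian. For fixed reals $s_1,\dots,s_n$ with sum zero, and uniformly in faces $a_1,\dots,a_n$ whose mutual distances lie in $[1,\sigma^3L]$,
\begin{equation}\label{eq.clt}
\Eb\exp\Big(i\sum_js_j\bar h(a_j)\Big)=\exp\Big(\frac14\sum_{j\ne k}s_js_k\Psi\big(\sigma^2\log|a_j-a_k|\big)\Big)+o(1).
\end{equation}
\end{thm}

\begin{remark}
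If the $\omega_e$ are i.i.d.\ with variance one, then $\af=\bfr=3$, which gives the formula in the abstract. If instead $\omega_e$ is the sum over the two faces adjacent to $e$ of i.i.d.\ face variables of variance one, then $\af=0$ and $\bfr=9$. In that case the variance is $\frac{27}{2\pi^4}\sigma^4\log^2r+o(1)$, with no single logarithm.
\end{remark}
\begin{remark}
The prediction for fixed $\sigma$ and $r\to\infty$ is not proved here. In our range the quantity \eqref{eq.main} is bounded. For i.i.d.\ weights its two terms have the same order when $\log r\asymp\sigma^{-2}$, and the second is the smaller one. We need $\lambda_0$ to be small in order to exclude, by a union bound, rare regions where the disorder is not perturbative. The condition $3\nmid L$ keeps the uniform Kasteleyn matrices invertible.
\end{remark}

\subsection{Super-rough surfaces}
For uniform or periodic weights in the liquid phase, the dimer height has logarithmic variance and is described by the Gaussian free field \cite{Ken01,KOS06}. This behavior survives small non-integrable interactions \cite{GMT17}. Quenched disorder is expected to change it. Cardy and Ostlund \cite{CO82} found a glassy line of fixed points for the random field XY model, and Toner and DiVincenzo \cite{TD90} deduced a variance of order $\log^2r$. Random-weight dimers are believed to belong to this class, and are the standard model for testing the prediction numerically \cite{ZLH99,BETZ04,PRLSW12}. The squared logarithm is attributed to the sample-to-sample fluctuations of $\bar h$, and this is the field measured in \cite{PRLSW12}. The corresponding flow for disordered Dirac fermions was computed, non-rigorously, by Guruswamy, LeClair and Ludwig \cite{GLL00}.

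Rigorous work has concentrated on special weights. Moulard and Toninelli \cite{MT25} and Bufetov, Petrov and Zografos \cite{BPZ25} treat layered disorder, which is believed to lie in a different class. The closest earlier work is that of Duits and Van Peski \cite{DVP25}, on an integrable family of independent Gamma weights on the Aztec diamond. They determine the free energy and the fluctuations of the turning points, but not those of the height in the bulk. Logarithmic lower bounds for other disordered height functions are proved in \cite{DEG26}. To our knowledge, no earlier paper derives the $\log^2r$ term for dimers with general independent weights.

\subsubsection{Comparison with the random-bond Ising model}
The scaling $\sigma^2\log r\asymp1$ is the usual one for marginal disorder, see \cite{CSZ17}. The planar random-bond Ising model is also a free fermion with marginal disorder. There, Mahfouf \cite{Mah25} proved crossing estimates up to scales polynomial in $1/\sigma$, and the preprint \cite{OAI26} obtains the pure scaling limit at fixed weak disorder. In that model the effective disorder is expected to decay with the scale. For dimers it does not: we show that one coupling stays constant and the other grows.

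\subsection{Ideas of the proof}
Write the Kasteleyn matrix as $K+V$, where $K$ has unit weights. The symbol of $K$ vanishes at $\pm p_*$ and $K^{-1}$ decays like $|x|^{-1}$, so that its square just fails to be summable.

\subsubsection{Uniform bounds}
Following Polchinski \cite{Pol84}, we integrate out the scales below $\ell=e^t$ and obtain an effective perturbation $u_t$. Each scale adds a nonlinear term of size $\sigma^2$, and there are $\sigma^{-2}$ scales, so the triangle inequality cannot show that $u_t$ keeps its initial size $\sigma$. We use a probabilistic induction on scales, in the spirit of Bricmont and Kupiainen \cite{BK91}.

\textbf{Observation 1:} only the last $O(|\log\sigma|)$ scales have to be estimated one by one. The earlier ones form a sum of many nearly independent small terms, whose tails are governed by its variance.

\subsubsection{The marginal couplings}
We follow this variance through the flow equation for cumulants, as Duch does for singular SPDEs \cite{Duc21}. By symmetry two couplings remain. The first, $g_A$, describes scattering that preserves $\pm p_*$, and the second, $g_M$, describes scattering that exchanges them.

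\textbf{Observation 2:} up to errors that are negligible after $\sigma^{-2}$ scales, $\dot g_M=0$ and $\dot g_A=g_M^2/(\sqrt3\pi)$.

These equations have the form predicted in \cite{CO82,GLL00}. Scale $t$ contributes a multiple of $g_A(t)$ to the variance of $\bar h$, and summing over $t$ gives \eqref{eq.Psi}.

\subsubsection{The height}
A height difference is the derivative of $\log\det(K+V)$ with respect to a connection with two point singularities; compare Dub\'edat \cite{Dub15}. We remove from each kernel the phase of the straight segment joining its arguments, as in gauge invariant magnetic perturbation theory \cite{Nen02}.

\textbf{Observation 3:} the remaining part of the derivative is contracted by the flow, so the height needs no renormalization of its own.

\section{Notations and preliminaries}
\subsection{Relevant notations}
Constants $c,C$ and implicit constants may depend on the law of $\omega$. We write $\sigma^{a-}$ for a quantity that is $O_\epsilon(\sigma^{a-\epsilon})$ for every $\epsilon>0$. Throughout, $\ell=\ell_t=e^t$ and $T_*=\lambda_0\sigma^{-2}$, with $\lambda_0\le1$.

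Kernels are functions on $\Zb^2\times\Zb^2$, multiplied as matrices. A convolution kernel has symbol $\widehat A(p)=\sum_vA(0,v)e^{ip\cdot v}$, and $\mathrm dp$ is normalized Haar measure on $(\mathbb R/2\pi\Zb)^2$. Let $K(x,x+v_j)=1$ and $V(x,x+v_j)=e^{\sigma\omega_{x,j}}-1$, all other entries being zero. The symbol $\mu(p)=1+e^{ip_1}+e^{ip_2}$ of $K$ satisfies $|\mu(p)|\asymp d(p):=\operatorname{dist}(p,\{\pm p_*\})$, and
\begin{equation}\label{eq.lin}
\mu(p_*+\theta)=Q(\theta)+O(|\theta|^2),\qquad \mu(-p_*+\theta)=-\overline{Q(\theta)}+O(|\theta|^2),\qquad Q(\theta):=i(\zeta\theta_1+\zeta^2\theta_2).
\end{equation}
The map $Q:\mathbb R^2\to\mathbb C$ has Jacobian $\sqrt3/2$, and $|Q|^2=\theta_1^2+\theta_2^2-\theta_1\theta_2$.

With $c_0$ from Lemma \ref{lem.ker} below, set
\begin{gather*}
\|A\|_t=\sum_ve^{c_0|v|/\ell}\sup_x|A(x,x+v)|,\\
|A|_{t,q}=\ell^2\sup_{x,y}\|A(x,y)\|_{L^q},\qquad \|A\|_{t,q}=\sum_v\Big(1+\frac{|v|}\ell\Big)\sup_x\|A(x,x+v)\|_{L^q}.
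\end{gather*}
The first norm is submultiplicative and decreases in $t$. Products in the other two are estimated by H\"older's inequality.

\begin{definition}\label{def.local}
A kernel $A$ depending on $\xi$ is \emph{$\ell$-local} if, for every $\xi$, we have $|A(x,y)|\lesssim\ell^{-2}e^{-c|x-y|/\ell}$, and $A(x,y)$ changes by $O(\ell^{-2}e^{-cn})$ when $\xi$ is altered outside the ball of radius $n\ell$ around $x$.
\end{definition}
The first of these bounds, even if it only holds in $L^q$, implies
\begin{equation}\label{eq.interp}
\|A\|_{t,q}\lesssim_\epsilon|A|_{t,q}^{1-\epsilon}\qquad\text{uniformly in }q.
\end{equation}

\subsection{The smoothing kernels}
Let $\nu=\nu_t=\ell^2-1$. For $0\le s\le t$ define
\begin{gather*}
R_t=(1+\nu KK^*)^{-1},\qquad S_t=R_t^4,\qquad E_t=8\ell^2KK^*R_t,\qquad \Gamma_t=40\,\ell K^*R_t^{13},\\
C_t=\int_0^t\ell_sS_s\Gamma_sS_s\dd s,\qquad P_{t,s}=S_tS_s^{-1},\qquad \Tc_{t,s}A=e^{t-s}P_{t,s}AP_{t,s}.
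\end{gather*}
Then $S_0=1$, $\dot S_t=-E_tS_t$ and $KC_t=1-R_t^{20}$.

\begin{lemma}\label{lem.ker}
There is $c_0>0$ such that the following hold.
\begin{enumerate}
\item Each $A\in\{R_t,\ell KR_t,\ell K^*R_t,E_t,\Gamma_t,P_{t,s}\}$ satisfies $\sum_ve^{3c_0|v|/\ell}|A(0,v)|\lesssim1$. The entries of $R_t^2$, $S_t$ and $\Gamma_t$ are $O(\ell^{-2}e^{-3c_0|x-y|/\ell})$.
\item The sum of $|P_{t,s}(0,\cdot)|$ over any square of side $\ell_s$ is $O(e^{-2(t-s)})$.
\item If $\|A(x,y)\|_{L^q}\lesssim\ell_s^{-2}e^{-c|x-y|/\ell_s}$, then in both norms $|\cdot|_{t,q}$ and $\|\cdot\|_{t,q}$,
\begin{equation}\label{eq.TS}
\Tc_{t,s}A=e^{t-s}S_tAS_t+O_\epsilon\big(e^{-(t-s)}|A|_{s,q}^{1-\epsilon}\big).
\end{equation}
\end{enumerate}
\end{lemma}
\begin{proof}
If $c_0$ is small and $|\operatorname{Im}p|\le6c_0/\ell$, then $|1+\nu\mu(p)\mu(-p)|\gtrsim(1+\ell d(\operatorname{Re}p))^2$. By Plancherel, $R_t$ and $\ell KR_t^2$ have square-summed norm $O(\ell^{-1})$ with the weight $e^{4c_0|v|/\ell}$. Cauchy--Schwarz gives the summed bound in (1) for these two kernels, and the pointwise bound for $R_t^2$. Viewing $R$ as a function of $\nu$, we have $\partial_\nu(\nu R)=R^2$. The weighted sum of $\nu KR_t$ is therefore $\lesssim\int_0^\nu(1+\nu')^{-1/2}\dd\nu'\lesssim\nu/\ell$, and likewise for $K^*$. Finally
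\[P_{t,s}=(\varrho+(1-\varrho)R_t)^4,\qquad \varrho=\nu_s/\nu_t\le e^{-2(t-s)},\]
and (1) follows.

Expand the fourth power, using the pointwise bound for $R_t^j$ when $j\ge2$ and the summed bound when $j\le1$. This shows that $\|P_{t,s}-S_t\|_t\lesssim e^{-2(t-s)}$, and that $P_{t,s}-S_t$ has absolute sum $O(e^{-4(t-s)})$ on each square of side $\ell_s$. Parts (2) and (3) follow by summing over such squares.
\end{proof}

\section{Construction of the flow}
Until Section \ref{sec.torus}, $\xi$ is i.i.d.\ on the whole of $\Zb^2$. The constructions of this section make sense for every individual $\xi$.

\subsection{The clipped flow}
Formally, $V_t=V(1+C_tV)^{-1}$ solves $\dot V_t=-V_t\dot C_tV_t$. For $u_t=\ell S_tV_tS_t$ this equation reads
\begin{equation}\label{eq.flow}
\dot u=u-Eu-uE-u\Gamma u .
\end{equation}
Its linear part has propagator $\Tc_{t,s}$. We modify it so that it can be solved for every environment.

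\begin{definition}
Fix a small constant $\eta>0$ and put $u_{0-}=V$. At each integer time $k\ge0$, let $u_k(x,y)$ be the point of $[-\eta\ell_k^{-2},\eta\ell_k^{-2}]$ nearest to $u_{k-}(x,y)$. If the two differ, the entry is \emph{clipped}. On $[k,k+1)$ let $u_t$ solve \eqref{eq.flow}. From now on $V_t:=\ell^{-1}S_t^{-1}u_tS_t^{-1}$.
\end{definition}

\begin{lemma}\label{lem.flow}
The flow exists for all time, $u_t$ is $\ell_t$-local, and
\begin{equation}\label{eq.env}
\|u_t\|_t\lesssim\eta^{1/4},\qquad |u_t(x,y)|\lesssim\eta^{1/2}\ell^{-2}e^{-c_0|x-y|/\ell},\qquad |u_t|_{t,q}\lesssim|u_k|_{k,q}\quad(k=\lfloor t\rfloor).
\end{equation}
The constants do not depend on $\eta$ or $q$.
\end{lemma}
\begin{proof}
Let $u'$ be the flow started from a kernel that agrees with $V$ outside a set $\mathcal D$ of rows. We show by induction on $k$ that
\begin{equation}\label{eq.ind}
\ell_k^2|A_k(x,y)|\le\min\big(2\eta,\,e^{-2c_0\mathfrak d(x,y)/\ell_k}\big),
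\end{equation}
both for $A=u$, $\mathfrak d=|x-y|$ and for $A=u-u'$, $\mathfrak d=\operatorname{dist}(x,\mathcal D)$. This is clear for $k=0$.

Given \eqref{eq.ind}, we have $\|u_k\|_k\lesssim\eta^{1/4}$. Since $\|E_t\|_k+\|\Gamma_t\|_k\lesssim1$ on $[k,k+1]$, the equation has a solution there with $\|u_t\|_k\lesssim\eta^{1/4}$. Both choices of $A$ then solve linear equations whose coefficients are bounded in $\|\cdot\|_k$. As $\mathfrak d$ is $1$-Lipschitz in each variable, Gronwall's inequality shows that $\sup\ell_k^2e^{c_0\mathfrak d/\ell_k}|A_t|$ grows by at most a constant factor. It starts below $(2\eta)^{1/2}$. Now $c_0/\ell_k\ge2c_0/\ell_{k+1}$, and clipping is $1$-Lipschitz and fixes $0$. This gives \eqref{eq.ind} at $k+1$ if $\eta$ is small, together with the bounds at intermediate times. The last bound in \eqref{eq.env} follows from Minkowski's and Gronwall's inequalities, bounding one factor of $u\Gamma u$ deterministically.
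\end{proof}

\subsection{Flux derivatives}
Fix $z_0\in(0,1)^2$ lying on no line through two lattice points, and represent the face $z$ by the point $z+z_0$. Join faces $a$ and $b$, at distance $r\ge1$, by a shortest path of the dual square lattice. Let $f(x,y)$ be the signed number of crossings of this path by the segment $[x,y]$. The sign is chosen so that $h(b)-h(a)=\sum_ef_e(\mathbf 1_{e\in\mathcal M}-\frac13)$, where $f_{(x,j)}=f(x,x+v_j)$. Then
\[\Phi(x,y,x'):=f(x,y)+f(y,x')-f(x,x')=\Phi_b(x,y,x')-\Phi_a(x,y,x'),\]
where $\Phi_z$ is, up to a fixed sign, the winding number of the triangle $(x,y,x')$ around $z+z_0$. Put
\[\partial A(x,y)=f(x,y)A(x,y),\qquad \{A,B\}(x,x')=\sum_y\Phi(x,y,x')A(x,y)B(y,x'),\]
so that
\begin{equation}\label{eq.bracket}
\{A,B\}=(\partial A)B+A\,\partial B-\partial(AB).
\end{equation}

Now multiply the entries of $K$, $K^*$ and $V$ by $e^{sf(x,y)}$, and let $D$ denote the derivative in $s$ at $0$. After this deformation $K$ and $K^*$ no longer commute. By convention, the factors $S$ and $E$ standing to the right of $V_t$ or $u$, or to the left of $\Gamma$, are built from $K^*K$, and all others from $KK^*$. With this convention $KC_t=1-R_t^{20}$ and \eqref{eq.flow} remain valid. Set $A^\flat=DA-\partial A$. Then
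\begin{equation}\label{eq.leibniz}
K^\flat=(K^*)^\flat=V^\flat=0,\qquad (AB)^\flat=A^\flat B+AB^\flat+\{A,B\}.
\end{equation}
These rules are linear in $\Phi$. We also use them with $\Phi=\Phi_z$, which corresponds to a path coming from infinity to $z$.

In accordance with \eqref{eq.flow} and \eqref{eq.leibniz}, we \emph{define} $u_t^\flat$ as the continuous solution of
\begin{equation}\label{eq.flat}
\begin{gathered}
\dot u^\flat=u^\flat-Eu^\flat-u^\flat E-u^\flat\Gamma u-u\Gamma u^\flat-F,\qquad u_0^\flat=0,\\
F=E^\flat u+uE^\flat+\{E,u\}+\{u,E\}+u\Gamma^\flat u+\{u,\Gamma\}u+\{u\Gamma,u\}.
\end{gathered}
\end{equation}
As long as no entry is clipped, $u_t^\flat=Du_t-\partial u_t$. Taking $\Phi=\Phi_z$, we obtain the stationary random field
\begin{equation}\label{eq.y}
y_t(z)=\Tr(\Gamma_t^\flat u_t+\Gamma_tu_t^\flat).
\end{equation}
Since $\Phi(x,y,x)=0$, this is $\Tr(\Gamma_tu_t)^\flat$. It is the contribution of the scale $\ell_t$ to $\bar h(z)$.

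\subsection{Main estimates}
\begin{prop}\label{prop.y}
Let $t\le T_*$. For every $\xi$ we have $|y_t(z)|\lesssim1$, and $y_t(z)$ changes by $O(e^{-cn})$ when $\xi$ is altered outside the ball of radius $n\ell$ around $z$. Moreover
\begin{equation}\label{eq.ybound}
\|y_t(0)\|_{L^4}\le\sigma^{1-},\qquad\|y_t(z)-y_t(0)\|_{L^2}\le\sigma^{1-}(|z|/\ell)^{1/2}.
\end{equation}
\end{prop}

\begin{prop}\label{prop.torus}
Let $L$ be as in Theorem \ref{thm.main} and $T_0=\log(\sigma L)$. Couple the environments of the torus and the plane so that they agree on a square of side $L$. If $a,b$ are within $\sigma^3L$ of its center and $1\le|a-b|\le\sigma^3L$, then
\[\Big\|\bar h(b)-\bar h(a)-\int_0^{T_0}\big(y_t(b)-y_t(a)\big)\dd t\Big\|_{L^2}\lesssim\sigma.\]
\end{prop}

Translations act unitarily on $L^2(\Pb)$. For $k\ge1$ let $\Pi_k$ be the spectral projection onto the frequencies $e^{-k-1}<|\theta|\le e^{-k}$, and let $\Pi_0$ correspond to $|\theta|>e^{-1}$. Write $\tilde y_t=y_t(0)-\Eb y_t(0)$. Proposition \ref{prop.y} implies
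\begin{equation}\label{eq.ortho}
\|\Pi_k\tilde y_t\|_{L^2}\le\sigma^{1-}e^{-|t-k|/2}.
\end{equation}
For $t\ge k$, apply \eqref{eq.ybound} with $z=\lceil\ell_k\rceil v_1$ and $z=\lceil\ell_k\rceil v_2$. For $t\le k$, note that $y_t$ has a spectral density, bounded by $\sum_z|\Cov(y_t(0),y_t(z))|\le\sigma^{2-}\ell_t^2$.

\begin{prop}\label{prop.shell}
There is $\delta>0$ such that, whenever $T\le T_*$ and $|\log\sigma|\le k\le T-|\log\sigma|$,
\[\Big\|\Pi_k\int_0^T\tilde y_t\dd t\Big\|_{L^2}^2=\frac1{2\sqrt3\,\pi^3}\Big(\af\sigma^2+\frac{\bfr^2\sigma^4k}{\sqrt3\,\pi}\Big)+O(\sigma^{2+\delta/3}).\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm.main} assuming Propositions \ref{prop.y}--\ref{prop.shell}]
By Proposition \ref{prop.torus} we may replace the increments of $\bar h$ by those of $\int_0^{T_0}y_t\dd t$.

\textbf{Step 1.} Let $r=|a-b|$ and $T=\max(0,\log(\sigma r))$. By \eqref{eq.ybound}, the scales $t>T$ contribute at most $\sigma^{1-}$ to the increment in $L^2$. By locality, $\int_0^Ty_t(a)\dd t$ and $\int_0^Ty_t(b)\dd t$ have covariance $O(e^{-c/\sigma})$. Up to this error, the second moment of their difference is
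\[2\sum_{k\ge0}\Big\|\Pi_k\int_0^T\tilde y_t\dd t\Big\|_{L^2}^2 .\]
By \eqref{eq.ortho}, the values of $k$ not covered by Proposition \ref{prop.shell} contribute $\sigma^{2-}$ in total. The others sum to $\Psi(\sigma^2T)+O(\sigma^{\delta/3})$. This proves \eqref{eq.main}.

\textbf{Step 2.} Let $Y_t=\sum_js_jy_t(a_j)$, which is centered. Cut $[0,T_0]$ into blocks of length $\sigma^{-1/2}$, separated by gaps of length $m=100|\log\sigma|$. There are $O(\sigma^{-3/2})$ blocks. By \eqref{eq.ortho}, $|\Cov(Y_s,Y_t)|\le\sigma^{2-}e^{-|t-s|/3}$, so the integral of $Y_t$ over the gaps has variance at most $\sigma^{1/2-}$.

Let $B_1,B_2,\dots$ be the integrals over the blocks. Put $U=e^{i(B_1+\dots+B_l)}$ and $U'=e^{iB_{l+1}}$, and let $s$ be the right endpoint of block $l$. Denote translates by $U(z)$ and $U'(z)$, and consider $|z|\le\ell_se^{m/2}$. By \eqref{eq.ybound}, $\|U'(z)-U'\|_{L^2}\lesssim e^{-m/4}$. Up to $O(e^{-c/\sigma})$, the variable $U$ depends only on $n$ balls of radius $\ell_s/\sigma$, so the average of $U(z)$ over these $z$ has variance $O(\sigma^{-2}e^{-m})$. Averaging the identity $\Cov(U,U')=\Cov(U(z),U'(z))$ over $z$ gives $|\Cov(U,U')|\lesssim\sigma^{20}$.

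It follows that $\Eb\exp(i\sum_lB_l)=\prod_l\Eb e^{iB_l}+o(1)$. The covariances between distinct blocks are negligible, and $\sum_l\Eb B_l^4\le\sigma^{-3/2}\sigma^{2-}\to0$. Lyapunov's theorem and \eqref{eq.main} give \eqref{eq.clt}.
\end{proof}

\section{Reduction to estimates for the flow}
In this section we deduce Propositions \ref{prop.y}--\ref{prop.shell} from a single statement about $u_t$, Proposition \ref{prop.flow} below.

For $\vp=(p_1,p_1';\dots;p_n,p_n')$ with $\sum_j(p_j'-p_j)=0$ modulo $2\pi$, define the cumulants
\[\kappa_n(t;\vp)=\sum_{x_1=0;\ x_2,\dots,x_n,\,y_1,\dots,y_n}e^{i\sum_j(p_j'\cdot y_j-p_j\cdot x_j)}\operatorname{Cum}\big(V_t(x_1,y_1),\dots,V_t(x_n,y_n)\big).\]
The function $\chi_n=\ell^{2-n}\kappa_n\prod_j\widehat S_t(p_j)\widehat S_t(p_j')$ is $\ell^{2-2n}$ times the same sum for $u_t$. By locality, a cumulant of $n$ entries of $u_t$ is $O(\ell^{-2n}e^{-c\Delta/\ell})$, where $\Delta$ is the diameter of the set of arguments. Hence, if $|u_t|_{t,5}\lesssim\sigma$, then
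\begin{equation}\label{eq.chi}
|\nabla^j_{\vp}\chi_n(t;\vp)|\le\sigma^{n-}\ell^j\qquad(n\le5,\ j\le2).
\end{equation}

For signs $\alpha,\beta,\alpha',\beta'$, let $g_t(\alpha,\beta;\alpha',\beta')=\kappa_2(t;\alpha p_*,\beta p_*;\alpha'p_*,\beta'p_*)$ if $\alpha+\alpha'=\beta+\beta'$, which is the condition for momentum conservation, and let it be $0$ otherwise. The flow commutes with the rotation $A(x,y)\mapsto A(\rho x,\rho y+v_1)$, and $e^{ip_*\cdot\rho x}=e^{ip_*\cdot x}$. So the rotation multiplies a factor with momenta $(\alpha p_*,\beta p_*)$ by $\zeta^{-\beta}$. Invariance of the law gives $\kappa_1(t;\pm p_*)=0$, and
\begin{equation}\label{eq.sym}
g_t(\alpha,\beta;\alpha',\beta')=\mathbf 1_{\alpha'=-\alpha,\ \beta'=-\beta}\cdot\begin{cases}g_A(t),&\alpha=\beta,\\ g_M(t),&\alpha\ne\beta,\end{cases}
\end{equation}
which defines $g_A$ and $g_M$. Let $\vp^*$ list the signs of the points $\pm p_*$ nearest to the entries of $\vp$. From \eqref{eq.chi} and $\widehat S_t(\pm p_*)=1$ we get
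\begin{equation}\label{eq.chi2}
\big|\chi_2(t;\vp)-g_t(\vp^*)\big|\le\sigma^{2-}\ell\sum_{p\in\vp}d(p).
\end{equation}

\begin{prop}\label{prop.flow}
If $\eta$ and then $\lambda_0$ are small enough, then for $t\le T_*$ and all $q\ge2$,
\begin{equation}\label{eq.subg}
|u_t|_{t,q}\le C\sigma\sqrt q,
\end{equation}
with $C$ independent of $q$ and $\lambda_0$. Moreover
\begin{equation}\label{eq.couplings}
g_A(t)=\af\sigma^2+\frac{\bfr^2\sigma^4t}{\sqrt3\,\pi}+O(\sigma^{3-}),\qquad g_M(t)=\bfr\sigma^2+O(\sigma^{3-}),\qquad|\nabla\kappa_1(t;\pm p_*)|\le\sigma^{2-}.
\end{equation}
\end{prop}
We assume this proposition for the rest of the section.

\subsection{Proof of Proposition \ref{prop.y}}\label{sec.y}
Define the \emph{mass} of a kernel by $M_t(A)=\ell^{-2}\sum_{x,y}|A(x,y)|$. Let $M_t^z$ be the same sum with the weight $e^{c_0(|x-z|+|y-z|)/(10\ell)}$, and $M_{t,q}$ the unweighted sum of $L^q$ norms. Multiplying by $B$ on either side increases $M_t$ and $M_t^z$ by a factor at most $\|B\|_t$. Consequently, for each of the three masses,
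\begin{equation}\label{eq.contract}
M_t(\Tc_{t,s}A)\lesssim e^{-(t-s)}M_s(A).
\end{equation}

\textbf{Step 1.} Take $\Phi=\Phi_z$. A lattice triangle with sides $v,v'$ lies in a parallelogram containing exactly $|v\wedge v'|$ points of $z_0+\Zb^2$. So at most $|v\wedge v'|$ of its translates contain $z+z_0$, and these lie within $|v|+|v'|+2$ of $z$. Hence
\begin{equation}\label{eq.tri}
M_t^z(\{A,B\})\lesssim\|A\|_t\|B\|_t,\qquad M_t^z(\{K,B\})+M_t^z(\{K^*,B\})\lesssim\ell^{-1}\|B\|_t .
\end{equation}
Applying \eqref{eq.leibniz} to $R+\nu K(K^*R)=1$ gives
\[R^\flat=-\nu RK\{K^*,R\}-\nu R\{K,K^*R\},\qquad(K^*R)^\flat=K^*R^\flat+\{K^*,R\}.\]
By Lemma \ref{lem.ker} and $\nu K^*RK=1-R$, we get $M_t^z(R^\flat)\lesssim\nu/\ell^2$ and $M_t^z(\ell(K^*R)^\flat)\lesssim1$. The same holds with $K$ and $K^*$ exchanged. Since $E=8\ell^2\nu^{-1}(1-R)$, the kernels $E^\flat$, $S^\flat$ and $\Gamma^\flat$ have $M_t^z\lesssim1$. Therefore $M_t^z(F)\lesssim1$, and $M_{t,q}(F)\lesssim\|u_t\|_{t,q}\le\sigma^{1-}$ for each fixed $q$.

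\textbf{Step 2.} Take $\Phi=\Phi_b-\Phi_a$ and $r=|a-b|$. Since $\sum_x|f(x,x+v)|\lesssim r|v|$, we have
\[M_t(\partial A)\lesssim(r/\ell)\|A\|_t,\qquad M_t(\partial K)+M_t(\partial K^*)\lesssim r/\ell^2.\]
Use $DR=-\nu R\big((\partial K)K^*+K\partial K^*\big)R$, the definition $A^\flat=DA-\partial A$, and \eqref{eq.bracket}. They show that the unweighted bounds of Step 1 for $E^\flat$, $\Gamma^\flat$ and $F$ hold with an extra factor $\min(1,r/\ell)$.

\textbf{Step 3.} Apply Duhamel's formula to \eqref{eq.flat}. By \eqref{eq.env}, \eqref{eq.contract} and Gronwall's inequality, if $\eta$ is small then each of the three masses satisfies
\begin{equation}\label{eq.gronwall}
M_t(u_t^\flat)\lesssim\int_0^te^{-3(t-s)/4}M_s(F_s)\dd s .
\end{equation}
For $\Phi=\Phi_z$ this gives $M_t^z(u_t^\flat)\lesssim1$ and $M_{t,q}(u_t^\flat)\le\sigma^{1-}$. For $\Phi=\Phi_b-\Phi_a$ it gives
\begin{equation}\label{eq.dipole}
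M_t(u_t^\flat)\lesssim(r/\ell)^{1/2},\qquad M_{t,q}(u_t^\flat)\le\sigma^{1-}(r/\ell)^{1/2}.
\end{equation}
As $|\Tr(AB)|\le M_t(A)\,\ell^2\sup|B|$, we obtain $|y_t|\lesssim1$ and \eqref{eq.ybound}.

Finally, alter $\xi$ outside the ball of radius $n\ell_t$ around $z$. By Lemma \ref{lem.flow}, for $s\le t$ the entry $u_s(x,y)$ changes by at most
\[C\ell_s^{-2}\exp\big(-c|x-y|/\ell_s-c(n-|x-z|/\ell_s)_+\big).\]
The change in $u^\flat$ solves an equation of the form \eqref{eq.flat}. Each term of its source contains this change of $u_s$, together with $\Phi_z$ or a kernel bounded in $M_s^z$. So the source has mass $O(e^{-cn})$, and \eqref{eq.gronwall} gives the locality of $y_t$. \qed

\subsection{Proof of Proposition \ref{prop.torus}}\label{sec.torus}
Here $u_t$ denotes the flow in the periodic environment. Let $n_0$ be a large constant and $T=\lfloor\log(L/n_0)\rfloor$. Note that $L\ge\sigma^{-3}$.

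\textbf{Step 1.} Within distance $L/3$ of any given point, the periodic environment can be coupled to agree with an i.i.d.\ one. By locality and \eqref{eq.subg}, the bound $\ell_k^2|u_k(x,y)|\le Ce^{-cn_0}$ fails with probability at most $e^{-c(n_0)/\sigma^2}$, for each integer $k\le T$ and each $x,y$. It is automatic when $|x-y|>L$. We now decrease $\lambda_0$ so that, by a union bound, it holds for all $k\le T$ and $x,y$ outside an event of probability $L^{-10}$. That event is negligible, since $|\bar h(b)-\bar h(a)|\lesssim L$ and $|y_t|\lesssim1$. We work on its complement, where no entry is clipped up to time $T$.

\textbf{Step 2.} For $\tau\in\{\pm1\}^2$, let $\det_\tau$ and $\Tr_\tau$ refer to the space of functions with $\varphi(x+Lv_j)=\tau_j\varphi(x)$ for $j=1,2$. Kasteleyn's formula (see \cite{KOS06,Ken09}) states that the partition function is
\[Z=\tfrac12\sum_\tau\pm\det\nolimits_\tau(K+V),\]
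with signs independent of the weights. Also $|\det_\tau(K+V)|\le Z$, because each term of the determinant is the weight of a matching up to sign.

On each of the four spaces, $W_t=V_t(1+C_tV)-V$ solves $\dot W_t=-V_t\dot C_tW_t$ with $W_0=0$. So $W_t=0$, the matrix $1+C_tV$ has inverse $1-C_tV_t$, and $K+V=(K+R_T^{20}V_T)(1+C_TV)$. Conjugating the first factor by $S_T$ and differentiating the second in time, we find
\begin{equation}\label{eq.det}
\det\nolimits_\tau(K+V)=\det\nolimits_\tau(K+N)\,\exp\int_0^T\Tr_\tau(\Gamma_tu_t)\dd t,\qquad N=\ell_T^{-1}R_T^{12}u_T .
\end{equation}
This identity persists under a small deformation by the periodization of $f$. Step 3 shows that the determinants are nonzero. Hence $\langle\sum_ef_e\mathbf 1_{e\in\mathcal M}\rangle$ is a combination of the four numbers $D\log\det_\tau(K+V)$, with coefficients of modulus at most $\frac12$ and of sum $1$. It therefore suffices to prove, for each $\tau$, that
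\begin{equation}\label{eq.goal}
D\log\det\nolimits_\tau(K+V)=\tfrac13\sum_ef_e+\int_0^{T_0}\big(y_t(b)-y_t(a)\big)\dd t+O(\sigma).
\end{equation}

\textbf{Step 3.} Let $G_\tau$ be the inverse of $K$ on the space indexed by $\tau$. Write it as $C_t+G_\tau R_t^{20}$ with $\ell_t=L$. Since $3\nmid L$, the allowed momenta satisfy $d(p)\gtrsim1/L$, so the second term has entries $O(1/L)$. Also $|\dot C_s(x,y)|\lesssim\ell_s^{-1}e^{-c|x-y|/\ell_s}$, and $C_\infty(x+v_j,x)=\frac13$ by symmetry. So $G_\tau$ has absolute row and column sums $O(L)$, and $G_\tau(x+v_j,x)=\frac13+O(1/L)$.

By Step 1 and \eqref{eq.env}, $G_\tau N$ has absolute row and column sums $O(n_0^3e^{-cn_0})$. We fix $n_0$ so that they are at most $\frac12$. The entries of $N$ are $O(L^{-3})$. Therefore $K+N$ is invertible, its inverse has row and column sums $O(L)$, and the entries of $(K+N)^{-1}-G_\tau$ are $O(1/L)$. In particular
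\[\Tr_\tau\big((K+N)^{-1}\partial K\big)=\tfrac13\sum_ef_e+O(r/L).\]
By Section \ref{sec.y}, $D(R_T^{12})$ and $Du_T$ have mass $O((r/L)^{1/2})$ per period. The entries of $u_T(K+N)^{-1}$ and $(K+N)^{-1}R_T^{12}$ are $O(1/L)$. Hence $\Tr_\tau((K+N)^{-1}DN)=O((r/L)^{1/2})=O(\sigma)$.

\textbf{Step 4.} Unfolding the periodization,
\[D\Tr_\tau(\Gamma_tu_t)=\sum_{x,n\in\Zb^2}\pm\big((D\Gamma_t)u_t+\Gamma_tDu_t\big)(x,x+nL).\]
For $t\ge T_0$ this is $O((r/\ell)^{1/2})$ by \eqref{eq.dipole}, and so its integral is $O(\sigma)$. For $t\le T_0$, the weighted bounds of Section \ref{sec.y} show that the terms with $n\ne0$ contribute $O((1+r/\ell)e^{-cL/\ell})$. The terms with $n=0$ give $y_t(b)-y_t(a)$ in the periodic environment. By locality this differs from its value in the plane by $O(e^{-c/\sigma})$. This proves \eqref{eq.goal}. \qed

\subsection{Proof of Proposition \ref{prop.shell}}
Let $C_1\ge10$ be a large integer, $\delta=1/(4C_1)$ and $m=\lceil\delta|\log\sigma|\rceil$. Put $l=k-2m$ and $j=l-C_1m\ge0$. By \eqref{eq.ortho}, we may restrict the integral to $|t-k|\le m$, with an error $\sigma^{1-}e^{-m/2}$ in $L^2$.

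\textbf{Step 1.} We first linearize. Let $A=e^{l-j}S_lu_jS_l$. The map $\Tc_{t,s}$ increases each of our two $L^q$ norms by a factor at most $Ce^{3(t-s)}$. By \eqref{eq.subg}, a given entry is clipped with probability at most $e^{-c/\sigma^2}$. So Duhamel's formula and \eqref{eq.TS} give, in both norms and for $l\le s\le k+m$,
\[u_s-\Tc_{s,l}A=O\big(e^{(9-C_1)m}\sigma^{1-}+e^{3(C_1+3)m}\sigma^{2-}\big)=O(e^{-m}\sigma^{1-}).\]
Solve \eqref{eq.flat} from time $l$. By \eqref{eq.contract}, the datum $u_l^\flat$ contributes mass at most $e^{-m}\sigma^{1-}$ at times $t\ge k-m$. The terms of degree two in $(u,u^\flat)$ contribute $\sigma^{2-}$. In the remaining terms, and in \eqref{eq.y}, replace $u_s$ by $\Tc_{s,l}A$. We obtain, in $L^2$,
\[\int_{k-m}^{k+m}y_t(0)\dd t=X+O(e^{-m}\sigma^{1-}),\qquad X=\sum_{x,y}B(x,y)A(x,y),\]
where the deterministic kernel $B$ depends only on $k$ and $m$. Each term of $X$ is a trace of $A$ against exponentially decaying kernels, with one insertion of $E^\flat$, $\Gamma^\flat$ or $\Phi_0$. The counting in Step 1 of Section \ref{sec.y} therefore gives $\sum|B(x,y)|\lesssim e^{C_2m}\ell_l^2$, with $C_2$ independent of $C_1$.

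\textbf{Step 2.} The spectral density of $X$ at frequency $\theta$ is
\[\ell_l^2\iint B_\theta(p)\overline{B_\theta(p')}\,\chi_2(j;p,p-\theta;-p',\theta-p')\dd p\dd p',\]
where $B_\theta(p)=\widehat S_l(p)\widehat S_l(p-\theta)\sum_{x,y}B(x,y)e^{ip\cdot x-i(p-\theta)\cdot y}$. Note that $|B_\theta(p)|\lesssim e^{C_2m}\ell_l^2(1+\ell_ld(p))^{-8}$. Let $|\theta|\le e^{-k}$. By \eqref{eq.sym} and \eqref{eq.chi2}, we may replace $\chi_2$ by $g_A(j)$ when $p$ and $p'$ are nearest to the same point $\pm p_*$, and by $0$ otherwise. The error in the density is at most $\ell_l^2e^{(2C_2-C_1)m}\sigma^{2-}$. Taking $C_1>2C_2$ and integrating over the shell, we conclude that
\begin{equation}\label{eq.univ}
\Big\|\Pi_k\int_0^T\tilde y_t\dd t\Big\|_{L^2}^2=\mathsf s_k\,g_A(j)+O(e^{-m/2}\sigma^{2-}),
\end{equation}
where $\mathsf s_k$ depends only on $k$ and $m$.

\textbf{Step 3.} To identify $\mathsf s_k$, we apply the same argument to a linear model. Let $V^0$ have independent $N(0,\sigma^2)$ entries on the edges and put $u_t^0=\Tc_{t,0}V^0$. Define $y_t^0$ by \eqref{eq.flat} and \eqref{eq.y} with the terms of degree two omitted, so that $y_t^0=\Tr(\dot C_t^\flat V^0)$.

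A direct computation gives $\|u_t^0(x,y)\|_{L^q}\lesssim_q\sigma\ell^{-2}e^{-c|x-y|/\ell}$, and \eqref{eq.chi2} with $g_A=3\sigma^2$. Thus \eqref{eq.ybound} holds for $y^0$ with the same proof. Next apply \eqref{eq.leibniz} to $\dot C=\ell\,(S\Gamma)S$. Both factors have exponentially decaying entries of size $\ell^{-2}$, so Step 1 of Section \ref{sec.y} gives $\sum_{|x-y|\le1}|\dot C_t^\flat(x,y)|\lesssim\ell$. Hence $y_t^0$ has spectral density $O(\sigma^2\ell^2)$. So \eqref{eq.ortho} and \eqref{eq.univ} hold for $y^0$, with the same $\mathsf s_k$ and with $T=\infty$.

Let $G=K^{-1}$ on the plane. We claim that
\begin{equation}\label{eq.response}
\int_0^\infty\big(y_t^0(b)-y_t^0(a)\big)\dd t=\lim_{t\to\infty}D\Tr(C_tV^0)=\Tr(G\,\partial V^0)-\Tr(G(\partial K)GV^0).
\end{equation}
The limit exists in $L^2$ by \eqref{eq.ybound}, so it is enough to identify the coefficient of each entry of $V^0$. Now $C_t$ is an off-diagonal block of $\psi_t\big(\begin{smallmatrix}0&K\\K^*&0\end{smallmatrix}\big)$, where $\psi_t(x)=(1-(1+\nu x^2)^{-20})/x$. An entry of $DC_t$ is therefore an integral over $p,p'$ of a bounded combination of divided differences of $\psi_t$ at $\pm|\mu(p)|$ and $\pm|\mu(p')|$. These are $O(|\mu(p)\mu(p')|^{-1})$ uniformly in $t$, and converge to the divided differences of $1/x$. Dominated convergence gives \eqref{eq.response}.

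\textbf{Step 4.} The right side of \eqref{eq.response} is $\sum_{e,e'}f_e\Sigma(e,e')V^0_{e'}$, where $\Sigma$ is real, symmetric and translation invariant. Its symbol is the Hermitian $3\times3$ matrix
\[\Sigma_{nn'}(\theta)=\tfrac13\delta_{nn'}-\int\frac{e^{ip\cdot v_n+i(p+\theta)\cdot v_{n'}}}{\mu(p)\mu(p+\theta)}\dd p .\]
One checks that $\sum_n\Sigma_{nn'}=\sum_ne^{i\theta\cdot v_n}\Sigma_{nn'}=0$. Hence
\[\Sigma=(\operatorname{tr}\Sigma)\,\frac{\mathsf n\mathsf n^*}{|\mathsf n|^2},\qquad\mathsf n=(e^{i\theta_2}-e^{i\theta_1},\ 1-e^{i\theta_2},\ e^{i\theta_1}-1).\]
Taking the increment across an edge of type $1$ multiplies a spectral density by $|\mathsf n_1|^2$. So $\int_0^\infty y_t^0\dd t$ has spectral density $\sigma^2(\operatorname{tr}\Sigma)^2/|\mathsf n|^2$ away from $\theta=0$.

Near $\pm p_*$, the function $1/\mu$ differs from the inverse of its linearization \eqref{eq.lin} by a bounded function. This difference, and the region away from $\pm p_*$, contribute to $\Sigma_{00}$ a $\frac12$-H\"older function of small $\theta$. For $|Q|<\varepsilon$ we have $\int_{|w|<\varepsilon}\frac{\mathrm d^2w}{w(w+Q)}=-\pi\overline Q/Q$. Adding the contributions of the two points,
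\[\Sigma_{00}=\text{const}+\frac1{\sqrt3\,\pi}\operatorname{Re}\frac{\overline Q}{Q}+O(|\theta|^{1/2})=\frac{\sqrt3}{2\pi}\frac{(\theta_1-\theta_2)^2}{|Q|^2}+O(|\theta|^{1/2}).\]
The constant is determined by the vanishing of $\mathsf n_0$ on the line $\theta_1=\theta_2$. By rotation, the same formula holds for $\Sigma_{11}$ and $\Sigma_{22}$, with numerators $\theta_2^2$ and $\theta_1^2$. So $\operatorname{tr}\Sigma=\sqrt3/\pi+O(|\theta|^{1/2})$, while $|\mathsf n|^2=2|Q|^2(1+O(|\theta|))$.

The integral of $|Q|^{-2}$ over a shell, for the normalized measure, is $1/(\sqrt3\pi)$. The shell therefore has spectral mass $\frac{\sqrt3}{2\pi^3}\sigma^2(1+O(e^{-k/2}))$. Comparing with \eqref{eq.univ} for $y^0$ gives $\mathsf s_k=1/(2\sqrt3\pi^3)+O(\sigma^{\delta/3})$. Inserting this and \eqref{eq.couplings} into \eqref{eq.univ} finishes the proof. \qed

\section{Proof of the estimates for the flow}
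It remains to prove Proposition \ref{prop.flow}. Its two parts are proved together by induction on the scale. We first state the part of the inductive step that concerns the couplings.

\begin{prop}\label{prop.cum}
Let $k\le T_*$. Suppose that for each fixed $q$ we have $|u_j|_{j,q}\lesssim\sigma$ and $|u_j-u_{j-}|_{j,q}\lesssim\sigma^{100}$ for all integers $1\le j\le k$. Then \eqref{eq.couplings} holds for $t<k+1$.
\end{prop}

\subsection{Proof of Proposition \ref{prop.flow} assuming Proposition \ref{prop.cum}}
Let $m=\lceil20|\log\sigma|\rceil$. Define
\[W_l=-\int_{l-1}^l\Tc_{l,s}(u_s\Gamma_su_s)\dd s,\qquad \hat u_k=\Tc_{k,j}u_j+\sum_{j<l\le k}\Tc_{k,l}W_l,\qquad j=\max(k-m,0).\]
For $k\ge1$, Duhamel's formula reads
\begin{equation}\label{eq.hat}
u_{k-}=\hat u_k+\sum_{j<l<k}\Tc_{k,l}(u_l-u_{l-}).
\end{equation}
We prove by induction on $k\le T_*$ that, for a large constant $C_0$,
\begin{equation}\label{eq.hyp}
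|\hat u_k|_{k,q}\le C_0\sigma\sqrt q\qquad\text{for }2\le q\le q_0:=\Big(\frac{\eta}{2eC_0\sigma}\Big)^2.
\end{equation}
The case $k=0$ holds because $|u_0|\lesssim\sigma|\omega|$ entrywise. Implicit constants below do not depend on $C_0$, $\eta$ or $q$, and $\sigma$ is chosen last.

\textbf{Step 1.} Suppose that \eqref{eq.hyp} holds up to time $k$. We first control the clipping. Let $N=e^{T_*}$. Let $\Omega_l$ be the event that, for each integer $l'\le l$, no entry $(x,y)$ with $|x|\le(T_*+1-l')N^3$ is clipped at time $l'$.

On $\Omega_{l-1}$, and for $|x|\le(T_*+1-l)N^3$, the sum in \eqref{eq.hat} at time $l$ involves only clipped entries at distance at least $N^3$ from $x$. It is therefore $O(e^{-N})$. Entries with $|x-y|>N^2$ are never clipped, by \eqref{eq.env}. By Markov's inequality, $\Pb(\ell_l^2|\hat u_l(x,y)|>\eta/2)\le e^{-q_0}$. An entry is clipped at time $0$ with probability $O(e^{-q_0})$ if $C_0$ is large. Hence
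\[\Pb(\Omega_k^c)\le N^Ce^{-q_0}\le e^{-q_0/2},\]
provided $\lambda_0$ is a small multiple of $\eta^2/C_0^2$.

By stationarity, for $l\le k$ and $q\le q_0$, we get $|u_l|_{l,q}\le C_0\sigma\sqrt q+\eta e^{-q_0/(2q)}+O(N^2e^{-N})$. For $q>q_0$ we use $|u_l|_{l,q}\le\eta$. In both cases
\begin{equation}\label{eq.allq}
|u_l|_{l,q}\lesssim C_0\sigma\sqrt q\qquad(l\le k,\ q\ge2).
\end{equation}
Also $|u_l-u_{l-}|_{l,q}\lesssim e^{-q_0/(2q)}$ for $1\le l\le k$, so Proposition \ref{prop.cum} applies. Thus \eqref{eq.hyp} for all $k\le T_*$ implies Proposition \ref{prop.flow}. In Steps 2--4 we assume \eqref{eq.hyp} before time $k$ and prove it at time $k$.

\textbf{Step 2.} Consider $W_l$ with $j<l\le k$. It is $\ell_l$-local. By \eqref{eq.interp}, \eqref{eq.env} and \eqref{eq.allq}, $|W_l|_{l,q}\lesssim(C_0\sigma\sqrt q)^{7/4}$.

Its mean is a convolution kernel whose symbol vanishes at $\pm p_*$, by the rotation argument that gave \eqref{eq.sym}. So this symbol is $O((C_0\sigma)^{3/2}\ell_ld(p))$. By \eqref{eq.TS} and Fourier inversion, $|\Tc_{k,l}\Eb W_l|_{k,q}\lesssim(C_0\sigma)^{3/2}$.

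For the centered part $\widetilde W_l$, fix $x,y$ and partition $\Zb^2$ into squares $\mathsf B$ of side $\lceil\ell_l\rceil$. Write
\[\ell_k^2(\Tc_{k,l}\widetilde W_l)(x,y)=\sum_{\mathsf B}a_{\mathsf B}Y_{\mathsf B},\qquad a_{\mathsf B}=e^{k-l}\sum_{x'\in\mathsf B}|P_{k,l}(x,x')|,\]
where $Y_{\mathsf B}$ is a signed average of $\ell_k^2(\widetilde W_lP_{k,l})(x',y)$ over $x'\in\mathsf B$. By Lemma \ref{lem.ker}, $\|a\|_2\lesssim1$ and $\|a\|_4\lesssim e^{-(k-l)/2}$. Part (2) of that lemma also gives $\|Y_{\mathsf B}\|_{L^q}\lesssim(C_0\sigma\sqrt q)^{5/3}$, and shows that $Y_{\mathsf B}$ changes by $O(e^{-cn})$ when $\xi$ is altered at distance greater than $n\ell_l$ from $\mathsf B$.

Decompose $Y_{\mathsf B}=\sum_{n\ge1}Y_{\mathsf B,n}$ into the increments of its conditional expectations on these neighborhoods. The terms are centered. Interpolating between the last two bounds,
\[\|Y_{\mathsf B,n}\|_{L^q}\lesssim D_nq^{3/4}\quad\text{for all }q\ge2,\qquad D_n=(C_0\sigma)^{3/2}e^{-cn}.\]
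Hence $\Eb e^{sY_{\mathsf B,n}}\le\exp(CD_n^2s^2+CD_n^4s^4)$ for all real $s$. For fixed $n$, the squares split into $O(n^2)$ classes within which these variables are independent. By Chernoff's bound, the sum over a class has $L^q$ norm $\lesssim D_n(\sqrt q\|a\|_2+q^{3/4}\|a\|_4)$. Summing over classes, $n$ and $l$, and adding the means, we obtain
\begin{equation}\label{eq.near}
\Big|\sum_{j<l\le k}\Tc_{k,l}W_l\Big|_{k,q}\lesssim m(C_0\sigma)^{3/2}\sqrt q+(C_0\sigma\sqrt q)^{3/2}.
\end{equation}

\textbf{Step 3.} We claim that
\begin{equation}\label{eq.far}
|\Tc_{k,j}u_j|_{k,q}\lesssim\sigma\sqrt q\qquad(2\le q\le q_0).
\end{equation}
It is essential that the constant does not involve $C_0$. If $j=0$, then $\Tc_{k,0}u_0=\ell_kS_ku_0S_k$ and $\Eb u_0$ is $O(\sigma^2)$ times $K$. The claim is then the usual bound for a weighted sum of finitely dependent sub-Gaussian variables.

Let $j=k-m$. By \eqref{eq.TS} it suffices to consider $X=\ell_k^2e^m(S_ku_jS_k)(x,y)$. By \eqref{eq.chi}, \eqref{eq.chi2} and \eqref{eq.couplings} at time $j$, for small $\sigma$,
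\[|\chi_1(j;p)|\lesssim\sigma\ell_jd(p)+\ell_j^2d(p)^2,\qquad|\chi_2(j;\vp)|\lesssim\sigma^2+\ell_j\sum_{p\in\vp}d(p).\]
Since $\widehat S_k\lesssim(1+\ell_kd)^{-8}$, Fourier inversion gives $|\Eb X|\lesssim\sigma+e^{-m}$ and $\operatorname{Var}X\lesssim\sigma^2+e^{-m}$.

To pass to higher moments, split $X-\Eb X$ according to the cell of side $\lceil\ell_j/\sigma\rceil$ that contains the first argument of $u_j$. The term of a cell at distance $\Delta$ from $x$ is bounded by $C\sigma^{-2}e^{-m}e^{-c\Delta/\ell_k}$, and the squares of these bounds sum to $O(\sigma^{-2})$. Replace each term by its conditional expectation given $\xi$ within $\ell_j/(3\sigma)$ of its cell. By locality the total error is $O(e^{-c/\sigma})$.

Now remove every $n$-th row and column of cells, with $n=\lceil\sigma^{-6}\rceil$. The squared bounds of the removed terms sum to $O(\sigma^4)$. These terms split into four classes of independent variables, so by Hoeffding's inequality their sum has $L^q$ norm $O(\sigma^2\sqrt q)$. The remaining cells form independent blocks. Each block is bounded by $Cn^2\sigma^{-2}e^{-m}\lesssim\sigma^6$, and their total variance is $O(\sigma^2)$. Bernstein's inequality bounds their sum by $C(\sigma\sqrt q+\sigma^6q)$ in $L^q$. As $q\le\sigma^{-2}$, this proves \eqref{eq.far}.

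\textbf{Step 4.} For $q\le q_0$ we have $C_0\sigma\sqrt q\le\eta$. So \eqref{eq.near} and \eqref{eq.far} give
\[|\hat u_k|_{k,q}\le C_0\sigma\sqrt q\,\big(CC_0^{-1}+Cm(C_0\sigma)^{1/2}+C\eta^{1/2}\big).\]
The bracket is at most $1$ if $C_0$ is large, $\eta$ is small, and then $\sigma$ is small. This closes the induction. \qed

\subsection{Proof of Proposition \ref{prop.cum}}
We write $C(p)$ and $\dot C(p)$ for the symbols. Both vanish at $\pm p_*$, and
\[C(p)=\frac{1-\widehat R(p)^{20}}{\mu(p)},\qquad|\dot C(p)|+\ell^{-1}|\nabla\dot C(p)|\lesssim\ell(1+\ell d(p))^{-41}.\]
Between integer times $\dot V_t=-V_t\dot C_tV_t$. The formula for a cumulant containing a product gives
\begin{equation}\label{eq.hier}
\dot\kappa_n(\vp)=-\sum_{j=1}^n\Big(\int\dot C(p)\,\kappa_{n+1}(p_j,p;p,p_j';\vp_{\ne j})\dd p+\sum_{I,J}\kappa_{|I|+1}(p_j,p_I;\vp_I)\,\dot C(p_I)\,\kappa_{|J|+1}(p_I,p_j';\vp_J)\Big).
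\end{equation}
Here $(I,J)$ runs over the ordered partitions of $\{1,\dots,n\}\setminus\{j\}$ into two possibly empty sets, and $p_I$ is fixed by momentum conservation. We call the two kinds of terms \emph{loops} and \emph{trees}.

By the hypothesis and locality, the jumps of $\chi_n$ and $\ell^{-1}\nabla\chi_n$ at integer times are $O(\sigma^{90})$. Their sum is smaller than every error term below, and we omit it. Since $u_0=\sigma\omega+O(\sigma^2)$ in each $L^q$, the initial cumulant $\kappa_n(0)$ and its derivatives are $O(\sigma^n)$, and
\[\kappa_1(0;p)=O(\sigma^2)\mu(p),\qquad g_A(0)=\af\sigma^2+O(\sigma^3),\qquad g_M(0)=\bfr\sigma^2+O(\sigma^3).\]

\textbf{Step 1.} Let
\[w=w_t(\vp)=\prod_{p\in\vp}(1+\ell d(p))^8,\qquad\Nc(\kappa)=\sup_{\vp}w^{-1}\big(|\kappa|+\ell^{-1}|\nabla\kappa|\big).\]
This norm decreases in $t$. By \eqref{eq.chi}, $\Nc(\kappa_n)\le\sigma^{n-}\ell^{n-2}$ for $n\le5$. A loop in \eqref{eq.hier} has norm $\lesssim\ell^{-1}\Nc(\kappa_{n+1})$, and a tree has norm $\lesssim\ell\Nc(\kappa_{|I|+1})\Nc(\kappa_{|J|+1})$. So $\Nc(\dot\kappa_n)\le\sigma^{(n+1)-}\ell^{n-2}$ for $n\le4$. Integrating in time,
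\begin{equation}\label{eq.irrel}
\Nc(\kappa_4)\lesssim\sigma^4+\sigma^{5-}\ell^2,\qquad\Nc(\kappa_3)\lesssim\sigma^3+\sigma^{4-}\ell,\qquad|\nabla\kappa_2|\lesssim(\sigma^2+\sigma^{3-}\ell)w,\qquad|\dot g_t|\le\sigma^{3-}.
\end{equation}
In particular, the first two claims in \eqref{eq.couplings} hold for $t\le3|\log\sigma|$.

\textbf{Step 2.} Let $t\ge3|\log\sigma|$ and $s\le t$. The last two bounds in \eqref{eq.irrel} give
\[\kappa_2(s;\vp)=g_t(\vp^*)+O\big((\sigma^{3-}(1+t-s)+\sigma^{2-}e^{-s})\,w_s^2\big).\]
If some entry of $\vp$ is at distance of order one from $\pm p_*$, this follows instead from $\Nc(\kappa_2)\le\sigma^{2-}$ and $w_s\gtrsim\ell_s$.

Insert this into the six trees of $\dot\kappa_3$ that have two factors $\kappa_2$. By \eqref{eq.irrel}, all other terms of $\dot\kappa_3$ have norm at most $\sigma^{4-}+\sigma^{5-}\ell_s$. Since $\ell_t\ge\sigma^{-3}$, integration over $s\in[0,t]$ yields
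\begin{equation}\label{eq.k3}
\kappa_3(t;\vp)=-\sum_{j}\sum_{|I|=|J|=1}g_t\big((p_j,p_I;\vp_I)^*\big)\,C_t(p_I)\,g_t\big((p_I,p_j';\vp_J)^*\big)+O(\sigma^{5-}\ell w^2).
\end{equation}

\textbf{Step 3.} We now compute $\dot g(\alpha,\beta;-\alpha,-\beta)$ from \eqref{eq.hier}. The trees vanish, because $\dot C(\pm p_*)=0$. Inserting \eqref{eq.k3} into the two loops gives an error $\sigma^{5-}$ and twelve terms of the form $\int\dot C(p)C(p')\,g\,g\dd p$. Four of them have $p'=\pm p_*$ and vanish.

In the other eight, the region where $d(p)$ is of order one is negligible. Let $p$ be near $\varepsilon p_*$ and $p'$ near $\varepsilon'p_*$. Up to exchanging the two internal lines or the two external factors, these terms are as follows.
\begin{enumerate}
\item Two terms with coefficient $g(\alpha,\varepsilon;-\alpha,\varepsilon')\,g(\varepsilon,\beta;\varepsilon',-\beta)$ and $p'=-p$.
\item Two terms with coefficient $g(\alpha,\varepsilon;\varepsilon',-\beta)\,g(\varepsilon,\beta;-\alpha,\varepsilon')$ and $p'-\varepsilon'p_*=p-\varepsilon p_*$.
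\item Four terms with coefficient $g(\alpha,\varepsilon;\varepsilon',\beta)\,g(\varepsilon,\varepsilon';-\alpha,-\beta)$ and $p'-\varepsilon'p_*=p-\varepsilon p_*$.
\end{enumerate}
By \eqref{eq.sym}, a nonzero coefficient requires $\varepsilon'=-\varepsilon$ in each case. Summed over $\varepsilon$, the three coefficients are
\[(g_A^2+g_M^2,\ g_A^2,\ 0)\quad\text{if }\alpha=\beta,\qquad\qquad(2g_Ag_M,\ 0,\ g_Ag_M)\quad\text{if }\alpha\ne\beta.\]

For the integrals, replace $\mu$ by its linearization \eqref{eq.lin}, with an error $O(1/\ell)$. Put $\varphi(x)=(1+x)^{-20}$ and change variables to $x=\ell^2|Q|^2$. In case (1), the integral near either point $\pm p_*$ is
\[\int\frac{-\partial_t\varphi(\ell^2|Q|^2)\,\big(1-\varphi(\ell^2|Q|^2)\big)}{|Q|^2}\,\frac{\mathrm d^2\theta}{4\pi^2}=\frac1{2\sqrt3\,\pi}\int_0^\infty-2\varphi'(1-\varphi)\dd x=\frac1{2\sqrt3\,\pi}=:\mathsf J.\]
In cases (2) and (3) the linear part of $\mu(p')$ has the opposite sign, so the integral is $-\mathsf J$. Therefore
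\begin{align*}
\dot g_A&=2\mathsf J(g_A^2+g_M^2)-2\mathsf Jg_A^2+O(\sigma^{5-})=\frac{g_M^2}{\sqrt3\,\pi}+O(\sigma^{5-}),\\
\dot g_M&=4\mathsf Jg_Ag_M-4\mathsf Jg_Ag_M+O(\sigma^{5-})=O(\sigma^{5-}).
\end{align*}
Integrating over a time $O(\sigma^{-2})$ gives the first two claims in \eqref{eq.couplings}.

\textbf{Step 4.} It remains to bound $\nabla\kappa_1$. We treat $p_*$, as $-p_*$ is symmetric. Let $\phi_t(p')=\nabla_p\kappa_2(t;p,p';p',p)|_{p=p_*}$. The trees in $\dot\kappa_2(p,p';p',p)$ add up to
\[-2\big(\kappa_1(p)\dot C(p)+\kappa_1(p')\dot C(p')\big)\,\kappa_2(p,p';p',p).\]
The product $\kappa_1(p)\dot C(p)$ vanishes to second order at $p_*$, and $|\kappa_1(p')\dot C(p')|\le\sigma^{1-}$. With \eqref{eq.irrel} this gives $|\dot\phi_t|\le(\sigma^{3-}+\sigma^{4-}\ell)w$, and so $|\phi_t|\lesssim(\sigma^2(1+t)+\sigma^{4-}\ell)w$. The tree $\kappa_1^2\dot C$ in $\dot\kappa_1$ has zero gradient at $p_*$. Hence
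\[|\partial_t\nabla\kappa_1(t;p_*)|=\Big|\int\dot C(p')\phi_t(p')\dd p'\Big|\lesssim\sigma^2(1+t)e^{-t}+\sigma^{4-}.\]
Integration in time gives $|\nabla\kappa_1(t;p_*)|\le\sigma^{2-}$. This proves Proposition \ref{prop.cum}, and with it Theorem \ref{thm.main}. \qed

\end{document}
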